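\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{a4wide}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\de}{\delta}
\newcommand{\ep}{\epsilon}
\newcommand{\pa}{\partial}
\newcommand{\Dh}{D^{\frac12}}
\newcommand{\cL}{\mathcal L}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cT}{\mathcal T}
\newcommand{\cF}{\mathcal F}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}

\begin{document}
\title[Uniqueness of minimal mass blow up for mBO]{Uniqueness and sharp asymptotics of the minimal mass blow up solution of the modified Benjamin-Ono equation}
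\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Martel and Pilod constructed a blow up solution $S$ of the mass critical equation $u_t+(u^3-Du)_x=0$ with the mass of the ground state $Q$, and left its uniqueness open. We prove that every $H^{\frac12}$ solution of this mass which blows up, in finite or infinite time, equals $S$ up to the symmetries of the equation. In particular, the blow up time is finite. We also show that $S$ is smooth and that
\[
S(t)-\frac1{t^{\frac12}}Q\left(\frac{\cdot-\ln t-\frac7\pi t\ln t-c_0t}{t}\right)\to0\quad\text{in $H^{\frac12}(\R)$ as $t\downarrow0$},
\]
and we identify the leading term of the remainder. The proof rests on a monotonicity formula for solutions of minimal mass. It needs no spectral information beyond the nondegeneracy of $Q$.
\end{abstract}
\maketitle

\section{Introduction}
\subsection{Main results}
We study real valued solutions of the modified Benjamin-Ono equation
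\begin{equation}\label{mBO}
u_t+(u^3-Du)_x=0,\qquad (t,x)\in\R\times\R,
\end{equation}
where $D=\cH\pa_x$ has symbol $|\xi|$ and $\cH$ is the Hilbert transform. The mass and the energy
\[
M(u)=\frac12\int u^2,\qquad E(u)=\frac12\int|\Dh u|^2-\frac14\int u^4
\]
are conserved. The symmetries are the translations, $u\mapsto-u$, $u\mapsto u(-t,-x)$, and the scaling $u\mapsto\mu^{\frac12}u(\mu^2t,\mu x)$, which preserves $M$ and multiplies $E$ by $\mu$. By Kenig and Takaoka \cite[Theorem 1.1]{KT}, \eqref{mBO} is locally well-posed in $H^s$ for $s\ge\frac12$, on a time interval depending only on the $H^{\frac12}$ norm of the data. By a solution we mean one given by that theorem. Thus regularity persists, and $\|\Dh u(t)\|_{L^2}\to\infty$ at a finite endpoint of the interval of existence.

Let $Q>0$ be the even ground state of $DQ+Q=Q^3$, see \cite{We,FL}, and put
\[
A=\frac12\int Q,\qquad p_0=\frac{A^2}2.
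\]
Solutions with $M(u)<M(Q)$ are global and bounded in $H^{\frac12}$. Martel and Pilod \cite{MP} showed that this threshold is sharp. They constructed a solution of mass $M(Q)$ which, as $t\downarrow0$, is asymptotic in $H^{\frac12}$ to a rescaled ground state of width $\la(t)\sim t$ and center $x(t)\sim\ln t$. They left open its uniqueness, and their estimates do not allow one to replace $\la(t)$ and $x(t)$ by explicit functions. The next two theorems settle both questions.

\begin{theorem}[Regularity and asymptotics]\label{th1}
There exist $c_0\in\R$, $T^+\in(0,\infty]$ and a maximal solution $S\in C^\infty((0,T^+);H^\infty)$ of \eqref{mBO}, with $M(S)=M(Q)$ and $E(S)=p_0$, such that the following holds. Let
\[
X(t)=\ln t+\frac7\pi\,t\ln t+c_0t,\qquad B(t,x)=\frac1{t^{\frac12}}Q\left(\frac{x-X(t)}t\right).
\]
For all $s\ge\frac12$ and $\varepsilon>0$, as $t\downarrow0$,
\begin{equation}\label{asym}
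\|D^s(S-B)(t)\|_{L^2}=O(t^{1-s-\varepsilon}),\qquad
\big\|(S-B)(t)+Ae^{\frac x2}\mathbf 1_{x<\ln t}\big\|_{L^2}=O(t^{1-\varepsilon}).
\end{equation}
\end{theorem}

\begin{theorem}[Uniqueness]\label{th2}
Let $-\infty\le T<T'$ and let $u\in C((T,T');H^{\frac12})$ be a solution of \eqref{mBO} such that
\[
M(u)=M(Q),\qquad \lim_{t\downarrow T}\|\Dh u(t)\|_{L^2}=\infty .
\]
Then $T$ is finite, $\mu=E(u)/p_0$ is positive, and for some $x_0\in\R$ and some choice of sign,
\[
u(t,x)=\pm\mu^{\frac12}S\big(\mu^2(t-T),\mu(x-x_0)\big).
\]
\end{theorem}

Blow up forward in time is covered by reflection. No decay, symmetry, additional regularity or blow up rate is assumed. It follows that every minimal mass blow up solution is smooth and satisfies
\[
\|\Dh u(t)\|_{L^2}^2\sim\frac{p_0\|\Dh Q\|_{L^2}^2}{E(u)\,|t-T|}.
\]
It also follows that the solution of \cite{MP} is $S$. The term $t\ln t$ in $X(t)$ is larger than the width of the bubble, so it cannot be omitted even for convergence in $L^2$. The $L^2$ estimate in the last remark of the arXiv version of \cite{MP}, where the center is $\ln t$, needs this correction.

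\subsection{Comments and references}
Merle \cite{Me93} classified minimal mass blow up for the critical nonlinear Schr\"odinger equation using the pseudo-conformal symmetry. Rapha\"el and Szeftel \cite{RS} proved existence and uniqueness for an inhomogeneous equation without this symmetry, by combining energy and virial functionals. For the critical generalized KdV equation, existence and uniqueness are due to Martel, Merle and Rapha\"el \cite{MMR}, and sharp asymptotics to Combet and Martel \cite{CM}. Zhang, Liu and Li \cite{ZLL} recently classified all its solutions at the threshold mass. The proof in \cite{MMR} uses a coercive virial estimate for the linearized flow, which goes back to \cite{MM}. The lack of such an estimate for \eqref{mBO} is one of the obstacles identified in \cite{MP}. We neither prove nor use one. To our knowledge, \cite{MP} was until now the only result on minimal mass blow up for \eqref{mBO} on the line.

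Two questions remain open. First, we do not prove that $T^+=\infty$, which is also asked in \cite{MP}. Theorem~\ref{th2} only shows that $T^+<\infty$ would force $S(T^+-t,-x)=\pm S(t,x-x_0)$. Second, we do not treat global solutions whose norm tends to infinity only along a sequence of times.

\subsection{Notation}
We write $\|\cdot\|$ and $(\cdot,\cdot)$ for the norm and scalar product of $L^2(\R)$, $\|\cdot\|_p$ for the $L^p$ norm, and $\hat h(\xi)=\int e^{-iz\xi}h(z)\,dz$. A bound by $\la^{m-}$ means a bound by $C_\varepsilon\la^{m-\varepsilon}$ for every $\varepsilon>0$. For $0<\la\le1$, set
\begin{gather*}
q=q(\la,z)=\la^{-\frac12}Q(z/\la),\qquad \de=\la\pa_\la,\qquad \La=\tfrac12+z\pa_z,\qquad\theta(z)=e^{\frac z2}\mathbf 1_{z<0},\\
\cL_\la=1+\la D-3\la q^2,\qquad \|w\|_\la^2=\|w\|^2+\la\|\Dh w\|^2 .
\end{gather*}
Then $\de q=-\La q$, $\cL_\la\La q=-q$ and $\int\La Q=-A$. We denote by $\Pi$ the orthogonal projection onto $\{q_z\}^\perp$.

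\subsection{Outline of the proof}
In Section~\ref{S2} we build approximate solutions $f$ of arbitrary order. Behind the bubble they carry the tail $-A\la^{\frac12}\theta$, without any cut-off.

In Section~\ref{S3} we write $u=f+w$ and study the linear functional $-(M'(f)+\la E'(f),w)$. By the conservation laws, it equals the linearized energy of $w$ minus $\la(E(u)-p_0)$, up to small errors. Because the tail is an exact exponential, all dangerous terms in its derivative cancel once we add a virial term and multiply by $\la^{-\frac12}$. The resulting quantity stays negative if it is negative at one time. Adding a virial term to the energy is the idea of \cite{RS}, as adapted in \cite{MP}. Linear functionals of this kind appear in \cite{MM,MP}, and the propagation of a sign recalls \cite{MR}.

Section~\ref{S4} constructs $S$ by compactness, following the scheme of \cite{Me90,MP}. From then on, $S$ itself serves as the profile. In Section~\ref{S5} we show that the energy of a minimal mass blow up solution cannot stay away from the bubble. We use localized masses and energies, in the spirit of \cite{MM,KM,KMR}. In Section~\ref{S6} we rescale $u$ so that its energy is slightly larger than $p_0$. The functional is then negative near the blow up time, hence later, and this forces $w=0$.

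\section{Blow up profile}\label{S2}
\subsection{Solitary waves and commutators}
We use the following facts from \cite{We,FL,KMR}; see also \cite[Section 2]{MP}. We have $|Q^{(j)}(y)|\lesssim\langle y\rangle^{-2-j}$ and $E(Q)=0$. The operator $\cL_\la$ is self-adjoint and Fredholm, with kernel $\R q_z$. For some $\kappa_0>0$,
\begin{equation}\label{coer}
(\cL_\la w,w)\ge\kappa_0\|w\|_\la^2-\kappa_0^{-1}\big[(w,q)^2+(w,\La q)^2+(w,\la q_z)^2\big].
\end{equation}
If $M(v)=M(Q)$, then $E(v)\ge0$, with equality only for $v=\pm q(\la,\cdot-x)$, $\la>0$. Moreover, by the compactness of optimizing sequences for the Gagliardo-Nirenberg inequality, if $M(v_n)=M(Q)$ and $E(v_n)=o(\|\Dh v_n\|^2)$, then for suitable signs and $x_n$,
\begin{equation}\label{var}
\|\pm v_n-q(\la_n,\cdot-x_n)\|_{\la_n}\to0,\qquad \la_n=\|\Dh Q\|^2/\|\Dh v_n\|^2 .
\end{equation}
We often use $\|w\|_p\lesssim\|w\|^{\frac2p}\|\Dh w\|^{1-\frac2p}$ for $2\le p<\infty$. For $\|w\|_\la\le1$, it gives
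\begin{equation}\label{GN}
\la^{\frac12}\|w\|_3^3+\la\|w\|_4^4\lesssim\|w\|_\la\|w\|^2 .
\end{equation}

The commutator estimates of \cite{Ca,BC} (see also \cite[Lemma 3.1]{DMP}) state that $\|\pa^j[\cH,\phi]\pa^lv\|\lesssim\|\phi^{(j+l)}\|_\infty\|v\|$. Note that $[D,\phi]v=\cH(\phi'v)+[\cH,\phi]v'$ and $\int\phi v'Dv=\frac12(v,\pa[\cH,\phi]v')$. Note also that
\[
T_\phi v:=\pa[D,\phi]v-\phi'Dv=\cH(\phi''v)+[\cH,\phi']v'+\pa[\cH,\phi]v'.
\]
Hence
\begin{gather}
\|[D,\phi]v\|\lesssim\|\phi'\|_\infty\|v\|,\qquad
\Big|\int\phi^2vDv-\|\Dh(\phi v)\|^2\Big|\lesssim\|\phi\|_\infty\|\phi'\|_\infty\|v\|^2,\label{C1}\\
\Big|\int\phi v'Dv\Big|\lesssim\|\phi''\|_\infty\|v\|^2,\label{C2}\\
\|T_\phi v\|\lesssim\|\phi''\|_\infty\|v\|,\qquad\|\pa T_\phi v\|\lesssim\|\phi''\|_\infty\|v'\|+\|\phi'''\|_\infty\|v\|.\label{C3}
\end{gather}
Estimate \eqref{C1} holds for Lipschitz $\phi$. It therefore applies to the square root of a nonnegative function with bounded second derivative.

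\subsection{Classes of functions}
Let $\Sigma^m$ be the set of smooth functions $\kappa$ on an interval $(0,\la_0]$ with $|\de^j\kappa|\lesssim\la^{m-}$ for all $j$. Let $\cY^m$ be the set of real valued $F\in C^\infty((0,\la_0];H^\infty)$ such that
\[
|\de^j\hat F(\la,\xi)|\lesssim\la^{m-}\langle\la\xi\rangle^{-n}\qquad\text{for all }j,n\ge0,
\]
and let $\cX^m=(\frac12-\pa_z)^{-1}\cY^m$. For $g\in\cX^m$ and $F\in\cY^m$,
\begin{equation}\label{norms}
\|g\|+\|g\|_\infty\lesssim\la^{m-},\quad\|D^sg\|\lesssim\la^{m+\frac12-s-}\ \ (s\ge\tfrac12),\quad\|D^sF\|\lesssim\la^{m-\frac12-s-}\ \ (s\ge0).
\end{equation}
Clearly $\cY^{m+1}\subset\cX^m\subset\cY^m$, the operators $\de$, $\la\pa_z$ and $\la D$ preserve each class, and $\pa_z$ and $D$ map $\cX^m$ to $\cY^m$.

\begin{lemma}\label{le:cl}
\begin{enumerate}
\item[(i)] $q\in\cY^{\frac12}$ and $z\La q\in\cY^{\frac32}$.
\item[(ii)] $\cX^m\cY^r\subset\cY^{m+r}$, $\cX^m\cX^r\subset\cX^{m+r}$ and $(\cX^m,\cY^r)\subset\Sigma^{m+r}$. In particular $q^2\in\cY^0$, and $\cL_\la-1$ maps $\cX^m$ to $\cY^{m+1}$.
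\item[(iii)] If $F\in\cY^r$ for some $r$ and $|\hat F|\lesssim\la^{m-}$, then $F\in\cY^m$. The same holds for the classes $\Sigma$.
\item[(iv)] For $m>0$, the operator $\cT F(\la,z)=\int_0^\infty F(\la e^{-\tau},z+\tau)\,d\tau$ maps $\cY^m$ to $\cX^m$ and inverts $\de-\pa_z$.
\item[(v)] If $F\in\cY^m$, then $\Pi F\in\cY^m$, and the solution $h=\cL_\la^{-1}\Pi F$ orthogonal to $q_z$ belongs to $\cY^m$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) We have $\hat Q(\omega)=(1+|\omega|)^{-1}\widehat{Q^3}(\omega)$. By the decay of $Q$, the functions $(\omega\pa_\omega)^j\hat Q$ and $(\omega\pa_\omega)^j\hat Q'$ are bounded and rapidly decreasing.

(ii) If $g\in\cX^m$, then $\|\langle\la\xi\rangle^n\de^j\hat g\|_1\lesssim\la^{m-}$. Apply Young's inequality and the Leibniz rule.

(iii) Use the Landau-Kolmogorov inequalities in the variable $\ln\la$, with derivatives of arbitrarily high order. Then interpolate with the weighted bounds.

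(iv) Define $G=\cT F$ on the Fourier side. Since $\cT$ commutes with $\de$, we have $|\de^j\hat G|\lesssim\la^{m-}$. Each use of the equation $i\xi\hat G=\de\hat G-\hat F$ gains a factor $\langle\xi\rangle^{-1}\le\langle\la\xi\rangle^{-1}$.

(v) The first claim follows from (ii). The map $(h,\gamma)\mapsto(\cL_\la h+\gamma q_z,(h,q_z))$ is an isomorphism from $H^{n+1}\times\R$ to $H^n\times\R$ and depends smoothly on $\la$. Scaling and differentiation in $\la$ give $\|(\la\pa_z)^n\de^jh\|\lesssim\la^{m-\frac12-}$. Hence $\|(\la\pa_z)^n\de^j(\la q^2h)\|_1\lesssim\la^{m-}$. We conclude from $h=(1+\la D)^{-1}(\Pi F+3\la q^2h)$.
\end{proof}

The leading correction to $q$ will be
\[
\sigma=\theta*\La q=(\tfrac12-\pa_z)^{-1}\La q\in\cX^{\frac12}.
\]
Since $(\de-\frac12)\La q=-\pa_z(z\La q)$ and $|\widehat{\La Q}(\omega)+A|\lesssim\min(1,|\omega|)$, we have
\begin{equation}\label{sigma}
(\de-\tfrac12)\sigma=z\La q-\tfrac12\theta*(z\La q)\in z\La q+\cX^{\frac32},\qquad\|\sigma+A\la^{\frac12}\theta\|\lesssim\la .
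\end{equation}

\begin{lemma}\label{le:K}
We have $(\La q,\sigma)-p_0\la\in\Sigma^2$. For $\kappa\in\Sigma^r$ with $r\ge1$, there is $\sigma_\kappa\in\cX^{r+\frac12}$ such that
\[
(\de-\pa_z)\sigma_\kappa-\kappa(\La q-\tfrac12\sigma)\in\cY^{r+\frac32},\qquad(\La q,\sigma_\kappa)-p_0\la\kappa\in\Sigma^{r+2}.
\]
\end{lemma}
\begin{proof}
Let $K=\theta(z)\big(\kappa(\la e^z)-\frac12\int_z^0\kappa(\la e^\tau)d\tau\big)$ and $\sigma_\kappa=K*\La q$. Then $|\de^j\hat K|\lesssim\la^{r-}\langle\xi\rangle^{-1}$, and $(\de+\frac12-\pa_z)K$ is $\kappa$ times the Dirac mass at $0$, minus $\frac12\kappa\theta$. So the first error equals $-K*\pa_z(z\La q)\in\cY^{r+\frac32}$. Next,
\[
(\La q,\sigma_\kappa)=\la\int_{y<0}K(\la,\la y)\,(\La Q*\La Q)(y)\,dy .
\]
The function $\La Q*\La Q$ is even, is $O(\langle y\rangle^{-2})$, and has integral $A^2$. Also $|K(\la,\la y)-\kappa(\la)|\lesssim\la^{r-}\min(1,\la|y|)$ for $y<0$. The second claim follows from Lemma~\ref{le:cl}~(iii). The same computation with $K=\theta$ treats $\sigma$.
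\end{proof}

\subsection{Profiles of arbitrary order}
For functions $f(\la,z)$ and $k(\la)$, set
\begin{equation}\label{ZPsi}
Z=Z(f)=f+\la(Df-f^3),\qquad\Psi=k\,\de f-Z_z .
\end{equation}
If $\la_t=k(\la)$ and $x_t=1/\la$, then $U=f(\la(t),x-x(t))$ satisfies $U_t+(U^3-DU)_x=\la^{-1}\Psi$.

\begin{proposition}\label{pr:prof}
For each $m\in\{\frac52,\frac72,\dots\}$ there exist $f=q+g$ and $k$ such that
\[
g-\sigma\in\cY^{\frac32},\quad Z-\sigma\in\cX^{\frac32},\quad k-1\in\Sigma^1,\quad\Psi\in\cY^m,
\]
and such that $M(f)-M(Q)$ and $E(f)-p_0$ belong to $\Sigma^{m-\frac12}$. For a constant $c_*$ independent of $m$,
\begin{equation}\label{law}
k=1+\frac{14}\pi\la|\ln\la|+c_*\la+O(\la^{2-}).
\end{equation}
\end{proposition}
\begin{proof}
Using $q+\la Dq=\la q^3$ and $\cL_\la\La q=-q$, we find
\begin{align}
Z(q+g)&=\cL_\la g-\la(3qg^2+g^3),\label{Zexp}\\
E(q+g)&=\la^{-1}(\La q,\cL_\la g)+\tfrac12(Dg,g)-\int\big(\tfrac32q^2g^2+qg^3+\tfrac14g^4\big).\label{Eexp}
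\end{align}
By induction on $m=\frac32,\frac52,\dots$, we construct $g=G+h\in\cX^{\frac12}$ and $k$ with $G-\sigma\in\cX^{\frac32}$, $h\in\cY^{\frac32}$, $k-1\in\Sigma^1$ and
\[
e_1:=k\de f-G_z\in\cY^m,\qquad e_2:=\Pi(Z-G)\in\cY^{m+1},\qquad e_3:=E(f)-p_0\in\Sigma^{m-\frac12}.
\]

\emph{Step 1. The case $m=\frac32$.} Take $k=1$, $G=\sigma$ and
\begin{equation}\label{g0}
g=\sigma^\flat+\cL_\la^{-1}\Pi(3\la q^2\sigma^\flat),\qquad\sigma^\flat=(1+\la D)^{-1}\sigma .
\end{equation}
Then $h=g-\sigma\in\cY^{\frac32}$ and $\Pi(\cL_\la g-\sigma)=0$. We get $e_1=\de g-\frac12\sigma\in\cY^{\frac32}$ from \eqref{sigma}, $e_2\in\cY^{\frac52}$ from \eqref{Zexp}, and $e_3\in\Sigma^1$ from \eqref{Eexp} and Lemma~\ref{le:K}.

\emph{Step 2. From $m$ to $m+1$.} We add to $k$, $G$ and $h$ the corrections
\begin{gather}
\kappa=p_0^{-1}\big[\la^{-1}(\La q,\cT e_1+e_2)-e_3\big]\in\Sigma^{m-\frac12},\label{kappa}\\
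\tilde G=\sigma_\kappa-\cT e_1\in\cX^m,\qquad\tilde h=-\cL_\la^{-1}\Pi\big((\cL_\la-1)\tilde G+e_2\big)\in\cY^{m+1}.\nonumber
\end{gather}
Modulo $\cY^{m+1}$, the new $e_1$ equals $e_1+\kappa(\frac12\sigma-\La q)+(\de-\pa_z)\tilde G$, which belongs to $\cY^{m+1}$ by Lemma~\ref{le:K}. The function $\tilde g=\tilde G+\tilde h\in\cX^m$ satisfies $\Pi(\cL_\la\tilde g-\tilde G)=-e_2$. So by \eqref{Zexp} the new $e_2$ lies in $\cY^{m+2}$. By \eqref{Eexp}, the new $e_3$ equals $e_3+\la^{-1}(\La q,\tilde G-e_2)$ modulo $\Sigma^{m+\frac12}$. This belongs to $\Sigma^{m+\frac12}$ by \eqref{kappa} and Lemma~\ref{le:K}.

\emph{Step 3. The direction $q_z$.} Write $Z-G=e_2+\gamma(\la)q_z$, so that $\Psi=e_1-\pa_ze_2-\gamma q_{zz}$. Since $Z_z$ is orthogonal to $f$ and to $Z$, we have
\[
(\Psi,E'(f))=k\,\de E(f),\qquad(\Psi,f)=k\,\de M(f),
\]
where $E'(f)=\la^{-1}(Z-f)\in-\la^{-1}q+\cX^{-\frac12}$. The first identity gives $\gamma\,(q_{zz},E'(f))\in\Sigma^{m-\frac32}$, while $\la^3(q_{zz},E'(f))\in\|Q'\|^2+\Sigma^1$. Thus $\gamma\in\Sigma^{m+\frac32}$ after decreasing $\la_0$. Hence $\Psi\in\cY^m$ and $Z-G\in\cY^{m+1}$. The second identity, together with $M(f)\to M(Q)$ as $\la\to0$, gives the estimate on the mass.

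\emph{Step 4. Proof of \eqref{law}.} The later corrections of $k$ lie in $\Sigma^2$, so it suffices to compute \eqref{kappa} for the profile \eqref{g0}. Let $\doteq$ denote equality modulo $c\la+O(\la^{2-})$, with $c$ any constant. Suppose that $\Phi=O(\langle\omega\rangle^{-1})$ is Lipschitz on each half line, and that $r$ is bounded with $r(\xi)=r_\pm|\xi|^{-1}+O(\xi^{-2})$ as $\xi\to\pm\infty$. Subtracting $r_\pm|\xi|^{-1}\mathbf 1_{|\xi|>1}$ from $r$, we see that
\begin{equation}\label{int}
\la\int\Phi(\la\xi)r(\xi)\,d\xi\doteq\big(r_+\Phi(0^+)+r_-\Phi(0^-)\big)\la|\ln\la| .
\end{equation}
Let $\Gamma=\widehat{\La Q}$ and $\Gamma_1=(1+|\omega|)^{-1}\Gamma$. Both are $C^3$ on each closed half line. Since $\widehat{Q^3}=2A+O(\omega^2)$,
\[
\Gamma=-A+3A|\omega|+O(\omega^2),\qquad\Gamma_1=-A+4A|\omega|+O(\omega^2).
\]
The function $Q_1=(1+D)^{-1}\La Q$ is $O(\langle y\rangle^{-2})$, as is the integrable kernel of $(1+D)^{-1}$ at infinity. With $\rho(y)=\int_y^\infty Q_1$,
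\[
\sigma^\flat(\la,\la y)=\la^{\frac12}\int_y^\infty e^{-\frac\la2(y'-y)}Q_1(y')\,dy'=\la^{\frac12}\big(\rho(y)+O(\la^{1-}\langle y\rangle)\big).
\]
Therefore $\la q^2\sigma^\flat-\la^{\frac12}(Q^2\rho)(z/\la)$, which belongs to $\cY^{\frac32}$, has $L^1$ norm $O(\la^{\frac52-})$. By Lemma~\ref{le:cl}~(iii) and (v),
\[
g\in\sigma^\flat+\la^{\frac12}\Theta(z/\la)+\cY^{\frac52},\qquad\Theta=\cL_1^{-1}\Pi(3Q^2\rho).
\]
Since $(1+D)\Theta=3Q^2(\rho+\Theta)+cQ'$, the function $\hat\Theta$ is continuous on $\R$ and $C^2$ on each closed half line. It decreases rapidly, together with its first two derivatives.

It follows that $\int q^2g^2\doteq0$ and $\la^{-1}(\La q,e_2)=-\int\La q\,(3qg^2+g^3)\doteq0$. The last two terms of \eqref{Eexp} lie in $\Sigma^2$. By \eqref{int},
\begin{align*}
\la^{-1}(\La q,\sigma)-p_0&=\frac1{4\pi}\int\frac{\Gamma(\la\xi)^2-A^2}{\frac14+\xi^2}\,d\xi\doteq-\frac{6p_0}\pi\la|\ln\la|,\\
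\tfrac12(Dg,g)&\doteq\frac\la{4\pi}\int\frac{|\xi|\,\Gamma_1(\la\xi)^2}{\frac14+\xi^2}\,d\xi\doteq\frac{p_0}\pi\la|\ln\la| .
\end{align*}
Hence $e_3\doteq-\frac{5p_0}\pi\la|\ln\la|$. Finally, $e_1=\de g-\frac12\sigma\in F+\cY^{\frac52}$, where
\begin{gather*}
\hat F=\la^{\frac32}\Big[\Phi_1(\la\xi)\frac{|\xi|}{\frac12-i\xi}+\Phi_2(\la\xi)\Big],\\
\Phi_1=\frac{\frac12(\Gamma_1-\Gamma)+\omega\Gamma_1'}{|\omega|},\qquad\Phi_2=\tfrac32\hat\Theta+\omega\hat\Theta'.
\end{gather*}
Let $F^\sharp=(\frac32-\pa_z)^{-1}F$. The Fourier transform of $(\de-\pa_z)F^\sharp-F=(\frac32-\pa_z)^{-1}(\de-\frac32)F$ is $O(\la^{\frac52})$. So $\cT e_1\in F^\sharp+\cX^{\frac52}$ by Lemma~\ref{le:cl}. We apply \eqref{int} to $\la^{-1}(\La q,F^\sharp)$. The term with $\Phi_2$ gives no logarithm, because $r_\pm=\pm i$ and $\Phi_2$ is continuous. For the other term, $r_\pm=-1$ and $\Gamma\Phi_1(0^\pm)=-\frac92A^2$. Thus $\la^{-1}(\La q,\cT e_1)\doteq\frac{9p_0}\pi\la|\ln\la|$, and $\kappa\doteq\frac{14}\pi\la|\ln\la|$.
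\end{proof}

\section{The monotonicity formula}\label{S3}
\subsection{Decomposition of the solution}
\begin{definition}
Let $f=q+g\in C^1((0,\la_0];H^3)$, let $k$ be continuous, and define $Z$ and $\Psi$ by \eqref{ZPsi}. The pair $(f,k)$ is \emph{admissible} if
\begin{gather}
\|g+A\la^{\frac12}\theta\|\lesssim\la^{\frac34},\qquad\|Z\|\lesssim\la^{\frac12},\qquad\|\de Z-\tfrac12Z-z\La q\|\lesssim\la^{\frac54},\label{A1}\\
|k-1|+\|\Dh g\|+\sum_{i\le2,\ j\le1}\|(\la\pa_z)^i\de^jg\|_{L^2\cap L^\infty}\lesssim\la^{\frac14}.\label{A2}
\end{gather}
\end{definition}
By \eqref{norms} and \eqref{sigma}, the pairs of Proposition~\ref{pr:prof} are admissible. Fix an admissible pair. Suppose that $\la_1$ and $d=\|u-f(\la_1,\cdot-x_1)\|_{\la_1}$ are small. Then there are unique parameters $(\la,x)$, depending continuously on $u$, such that
\begin{equation}\label{dec}
\begin{gathered}
w=u(\cdot+x)-f(\la)\quad\text{satisfies}\quad(w,\La q)=(w,q_z)=0,\\
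|\la/\la_1-1|+|x-x_1|/\la_1+\|w\|_\la\lesssim d .
\end{gathered}
\end{equation}
This follows from the implicit function theorem. Indeed, by \eqref{A2}, the Jacobian of $((w,\La q),(w,\la q_z))$ with respect to $(\ln\la,x/\la_1)$ is close to the diagonal matrix with entries $\|\La Q\|^2$ and $\|Q'\|^2$.

Along a solution of \eqref{mBO} the parameters are $C^1$. From now on, a prime on a function of time denotes $\la\frac d{dt}$, at fixed $z$. Let
\[
a=\la_t-k,\quad b=\la x_t-1,\quad\cL_f=1+\la D-3\la f^2,\quad\cN=\la(3fw^2+w^3).
\]
Then
\begin{equation}\label{eqw}
w'=\pa_z(\cL_fw-\cN)+b(f+w)_z-a\,\de f-\Psi .
\end{equation}
Differentiating the orthogonality conditions gives a linear system for $(\la a,b)$. Its matrix is, up to signs, close to the same diagonal matrix, and \eqref{GN} yields
\begin{equation}\label{mod}
\la|a|+|b|\lesssim\|w\|+\la\|\Psi\| .
\end{equation}
For a smooth bounded weight $\psi(t,z)$, integration by parts in \eqref{eqw} gives
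\begin{equation}\label{kato}
\begin{aligned}
\frac12\Big(\int\psi w^2\Big)'={}&\frac12\int\big(\psi'-(1+b)\psi_z\big)w^2-\la\int(\psi_zw+\psi w_z)Dw\\
&+\la\int\psi_z\big(\tfrac32f^2w^2+2fw^3+\tfrac34w^4\big)-\la\int\psi f_z(3fw^2+w^3)\\
&+(\psi w,\,bf_z-a\,\de f-\Psi).
\end{aligned}
\end{equation}
We carry out such computations for smooth solutions. The resulting inequalities, in integrated form, extend to $H^{\frac12}$ solutions by continuity of the flow on compact time intervals.

\subsection{The functional}
Fix smooth functions $\Phi_-,\Phi_0,\Phi_+\ge0$ with sum $1$, such that $\Phi_+$ is nondecreasing, $\Phi_+=0$ on $(-\infty,1]$, $\Phi_+=1$ on $[2,\infty)$, and $\Phi_-(y)=\Phi_+(-y)$. For $R\ge1$ and $i\in\{-,0,+\}$, let $\chi_i=\Phi_i(z/(\la R))^{\frac12}$, and let $\psi_0=\int_0^z\chi_0^2$. Define
\begin{gather*}
I=-(Z,w),\qquad\cG=\frac12\int\psi_0w^2,\qquad\cF=I+\cG,\qquad Y=\la^{-\frac12}\cF,\\
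\cD=\tfrac12\big(\|w\|^2-\|\chi_0w\|^2\big)+(\cL_\la\chi_0w,\chi_0w).
\end{gather*}
Errors are measured by
\[
\ep=R^{-\frac12}+R\big(\la^{\frac14}+\|w\|_\la\big),\qquad\eta=\la^{-1}\|\Psi\|_{H^1}+|M(u)-M(f)|+|E(f)-p_0| .
\]
Implicit constants do not depend on $R$.

\begin{proposition}\label{pr:mon}
There is $\kappa_1>0$ such that, if $\ep$ is small enough and $\eta\le1$, then
\begin{gather}
\cF=\tfrac12(\cL_\la w,w)-\la\big(E(u)-p_0\big)+O(\ep\|w\|^2+\eta),\label{Fsize}\\
(\cL_\la w,w)\ge\kappa_1\|w\|_\la^2-C\eta,\qquad\cD\ge\kappa_1\|w\|^2-C\eta,\label{Dsize}\\
Y'=\tfrac k2Y-\la^{-\frac12}\big(\cD+O(\ep\|w\|^2+\eta)\big).\label{Yeq}
\end{gather}
In particular,
\begin{equation}\label{Ymon}
Y'\le\tfrac k2Y+C\la^{-\frac12}\eta .
\end{equation}
\end{proposition}
\begin{proof}
In this proof, $\approx$ denotes equality up to $O(\ep\|w\|^2+\eta)$. Expanding $M+\la E$ at $f$, we get
\[
I=\tfrac12(\cL_fw,w)-\la\int(fw^3+\tfrac14w^4)-\big(M(u)-M(f)\big)-\la\big(E(u)-E(f)\big).
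\]
Since $|\psi_0|\lesssim\la R$, we have $\cG\approx0$, and \eqref{Fsize} follows from \eqref{GN} and \eqref{A2}. Expanding the mass alone,
\begin{equation}\label{mass}
(f,w)=-\tfrac12\|w\|^2+O(\eta),\qquad\text{hence}\qquad|(q,w)|\lesssim\ep\|w\|+\eta .
\end{equation}
The scalar products of $(1-\chi_0)w$ with $q$, $\La q$ and $\la q_z$ are $O(R^{-\frac32}\|w\|)$. So \eqref{coer}, applied to $w$ and to $\chi_0w$, gives \eqref{Dsize}.

\emph{Derivative of $I$.} We have the identities
\[
Z_z=k\de f-\Psi,\qquad(Z,f_z)=0,\qquad k(Z,\de f)=(Z,\Psi),\qquad\cL_f\de f=\de Z-Z+f,
\]
the last one being obtained by applying $\de$ to the definition of $Z$. Therefore \eqref{eqw} yields
\[
(Z,w)'=(k+a)(\de Z,w)+(Z,w')=a(\de Z,w)+k(Z-f,w)+k(\de f,\cN-bw)+O(\eta).
\]
By \eqref{A1} and \eqref{mod}, $a(\de Z,w)\approx\frac a2(Z,w)+a(z\La q,w)$. Since $(w,\La q)=0$, we have $b(\de f,w)=b(\de g,w)\approx0$. By \eqref{A2} and \eqref{GN}, $k(\de f,\cN)\approx-3\la\int q\La q\,w^2$. With \eqref{mass}, we obtain
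\begin{equation}\label{Ieq}
I'\approx\Big(k+\frac a2\Big)I-a(z\La q,w)-\frac12\|w\|^2+3\la\int q\La q\,w^2 .
\end{equation}

\emph{Derivative of $\cG$.} We use \eqref{kato} with $\psi=\psi_0$. Note that
\[
|\psi_0-z|\le|z|\mathbf 1_{|z|>\la R},\qquad|\pa_z^2\psi_0|\lesssim(\la R)^{-1},\qquad|\psi_0'|\lesssim(1+|a|)\la R .
\]
By \eqref{mod}, the terms with $\psi_0'$ and $b\,\pa_z\psi_0$ are $\approx0$. By \eqref{C1} and \eqref{C2}, the terms with $Dw$ add up to $-\la\|\Dh(\chi_0w)\|^2+O(R^{-1}\|w\|^2)$. The cubic and quartic terms are $\approx0$ by \eqref{GN}, since $|f|+|\psi_0f_z|\lesssim\la^{-\frac12}$. By \eqref{A2} and the decay of $Q$,
\[
\la\big(\tfrac32\chi_0^2f^2-3\psi_0ff_z\big)=3\la(q^2-q\La q)+O(\ep)\quad\text{in }L^\infty .
\]
Next, $\|\psi_0\de f+z\La q\|\lesssim\la R^{-\frac12}+\la^{\frac54}R$, so that $-a(\psi_0w,\de f)\approx a(z\La q,w)$. Finally, $\|\psi_0f_z-zq_z\|\lesssim\ep$ and $(zq_z,w)=-\frac12(q,w)$, so that $b(\psi_0w,f_z)\approx0$ by \eqref{mass}. Hence
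\begin{equation}\label{Geq}
\cG'\approx-\frac12\|\chi_0w\|^2-\la\|\Dh(\chi_0w)\|^2+3\la\int(q^2-q\La q)w^2+a(z\La q,w).
\end{equation}
We add \eqref{Ieq} and \eqref{Geq}. Since $(k+\frac a2)\cG\approx0$ and $\la\int q^2(1-\chi_0^2)w^2\approx0$, we find $\cF'\approx(k+\frac a2)\cF-\cD$. As $\la'/\la=k+a$, this is \eqref{Yeq}.
\end{proof}

\section{Uniform estimates and construction of $S$}\label{S4}
Let $N$ be a large integer, and take $(f,k)$ from Proposition~\ref{pr:prof} with $m\ge2N+3$. Define $\bar\la$ and $\bar x$ by $\bar\la_t=k(\bar\la)$, $\bar\la(0)=0$, $\bar x_t=1/\bar\la$ and $\bar x(t)-\ln t\to0$ as $t\downarrow0$. By \eqref{law}, for a constant $c_0$ independent of $N$,
\begin{equation}\label{param}
\bar\la(t)=t+O(t^{2-}),\qquad\bar x(t)=X(t)+O(t^{2-}).
\end{equation}
Let $U(t,x)=f(\bar\la(t),x-\bar x(t))$.

\begin{proposition}\label{pr:ex}
For each integer $s\ge5$ there is $C_s$ such that, for all large $N$, there exists a solution $S_N\in C((0,t_*];H^s)$ of \eqref{mBO}, for some $t_*>0$, with
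\[
\|S_N(t)-U(t)\|_{H^s}\lesssim t^{N-C_s},\qquad M(S_N)=M(Q),\qquad E(S_N)=p_0 .
\]
\end{proposition}
\begin{proof}
Let $t_n\downarrow0$, and let $u_n$ be the solution with $u_n(t_n)=U(t_n)$. All estimates below are uniform in $n$, on $[t_n,t_*]$ with $t_*$ small.

\emph{Step 1. $L^2$ estimate.} Fix $R$ large and decompose $u_n$ as in \eqref{dec}. We work under the bootstrap assumptions $\|w\|_\la\le t$ and $|\la-\bar\la|\le t^2$. Then $\eta+|E(u_n)-p_0|\lesssim t^{2N}$ and $k/(2\la)\le1/t$. Since $Y(t_n)=0$, \eqref{Ymon} and Gr\"onwall's lemma give $Y\le Ct^{2N-\frac12}$. By \eqref{Fsize} and \eqref{Dsize}, $\|w\|_\la\lesssim t^N$. By \eqref{mod},
\[
|\la_t-k(\la)|+|x_t-1/\la|\lesssim t^{N-1}.
\]
Since $|\pa_\la k|\lesssim\la^{-\frac12}$, we obtain $|\la-\bar\la|\lesssim t^N$ and $|x-\bar x|\lesssim t^{N-1}$. This closes the bootstrap. So $u_n$ exists on $[t_n,t_*]$, and $r=u_n-U$ satisfies $\|r\|\lesssim t^{N-2}$.

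\emph{Step 2. $H^s$ estimate.} With $W=3U^2$, we have
\[
r_t=\pa_x(Dr-Wr-3Ur^2-r^3)-\bar\la^{-1}\Psi .
\]
The exponents $C,C'$ below depend on $s$ but not on $N$. The norms of $U$, $W$ and $W_t$ in $W^{s+3,\infty}$ are $O(t^{-C})$. Set $\zeta=\pa_x^{s-1}r$ and consider the modified energy
\[
\cE=\|\zeta_x\|^2-\Big(s+\frac12\Big)\int W\zeta D\zeta .
\]
We call a term harmless if it is $O(t^{-C}\|r\|_{H^{s-1}}\|r\|_{H^s})$. The linear terms of the equation contribute $-(2s+1)\int W_x\zeta_x^2$ to $\frac d{dt}\|\zeta_x\|^2$, up to harmless terms. Next,
\[
\frac d{dt}\int W\zeta D\zeta=\int W_t\zeta D\zeta+(2WD\zeta+[D,W]\zeta,\zeta_t).
\]
By \eqref{C3}, the term $D\zeta_x$ of $\zeta_t$ contributes $-2\int W_x(D\zeta)^2$ up to a harmless term. By the bound on $[\cH,W_x]\pa_x$, this equals $-2\int W_x\zeta_x^2$ up to a harmless term. The term $-\pa_x^s(Wr)$ of $\zeta_t$ has a harmless contribution by \eqref{C1} and \eqref{C2}. So the integrals $\int W_x\zeta_x^2$ cancel. The nonlinear terms are estimated by the Leibniz rule, with one integration by parts when $s+1$ derivatives fall on $r$. We get
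\[
\frac{d\cE}{dt}\lesssim t^{-C}\big(\|r\|_{H^{s-1}}+\|r\|_{H^s}^2+\|r\|_{H^s}^3+t^N\big)\|r\|_{H^s}.
\]
Assume $\|r\|_{H^s}\le t^C$. Using $\|r\|_{H^{s-1}}\lesssim\|r\|^{\frac1s}\|r\|_{H^s}^{1-\frac1s}$ and Step 1, we find
\[
\frac{d\cE}{dt}\lesssim\|r\|_{H^s}^2+t^{2N-C'},\qquad\|r\|_{H^s}^2\lesssim\cE+O(t^{2N-C'}).
\]
Gr\"onwall's lemma gives $\|r\|_{H^s}\lesssim t^{N-C_s}$, which improves the assumption for $N$ large.

\emph{Step 3. Compactness.} A subsequence of $u_n$ converges in $C^2_{\rm loc}$ in space, locally uniformly in time, to a solution $S_N\in L^\infty_{\rm loc}((0,t_*];H^s)$ with the same bound. By the $L^2$ energy estimate for the difference of two $H^2$ solutions, it is the solution of \cite{KT}. Its mass and energy are found by letting $t\downarrow0$.
\end{proof}

Fix $s=5$ and $N\ge C_5+20$ large, and let $S$ be the maximal extension of $S_N$. Define $f^\sharp$ by
\[
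f^\sharp(\bar\la(t),z)=S(t,z+\bar x(t)).
\]
The pair $(f^\sharp,k)$ has residual zero, so $k\de(f^\sharp-f)=\pa_z(Z(f^\sharp)-Z(f))-\Psi$. Hence $f^\sharp-f$ and $\de(f^\sharp-f)$ are $O(\la^{10})$ in $H^3$, and $(f^\sharp,k)$ is admissible. \emph{From now on we use this pair and denote it by $(f,k)$.} For every solution of mass $M(Q)$ we then have $\eta=0$.

\section{Control of the energy away from the bubble}\label{S5}
Let $u$ be as in Theorem~\ref{th2}. It is not a solitary wave, so $E(u)>0$. After scaling, we may assume $E(u)=p_0$. By \eqref{var} and continuity in time, after a change of sign, the decomposition \eqref{dec} holds for $t$ near $T$, and $\la+\|w\|_\la\to0$ as $t\downarrow T$. By Proposition~\ref{pr:mon}, $\|w\|_\la^2\lesssim|(Z,w)|\lesssim\la^{\frac12}\|w\|$. Thus $\|w\|_\la^2\lesssim\la$. The goal of this section is the following improvement.

\begin{proposition}\label{pr:seq}
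We have $\liminf_{t\downarrow T}\la^{-1}\|w\|_\la^2=0$.
\end{proposition}

Let $v=g+w=u(t,\cdot+x(t))-q$. By \eqref{A1}, \eqref{A2} and \eqref{mod},
\begin{equation}\label{vb}
\|v\|\lesssim\la^{\frac12},\qquad\|\Dh v\|\lesssim1,\qquad|\la_t|\lesssim\la^{-\frac12},\qquad|b|\lesssim\la^{\frac12}.
\end{equation}
The function $v$ satisfies \eqref{eqw}, and hence \eqref{kato}, with $(f,a,\Psi)$ replaced by $(q,\la_t,0)$. When we approximate $u$ by smooth solutions below, we keep the parameters $\la(t)$ and $x(t)$ of $u$. Set
\[
\cE_\pm(t)=\|\Dh(\chi_\pm v)\|^2 .
\]
The time $t_1>T$ is always close to $T$, depending on $R$.

\subsection{Energy on the left}
\begin{lemma}\label{le:left}
If $x(t)\to-\infty$ as $t\downarrow T$, then $\limsup_{t\downarrow T}\cE_-(t)\lesssim R^{-\frac12}$.
\end{lemma}
\begin{proof}
Let $T<t_0<t_1$. For $t\in[t_0,t_1]$, put
\[
d=x(t)-x(t_0),\qquad\ell=R\la(t_0)+\frac d4,\qquad\phi=\Phi_-(z/\ell).
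\]
By \eqref{vb}, $|\la_t|\lesssim\la^{\frac12}x_t$. Therefore $\la\le\ell$ and $\la^{\frac12}\le\la(t_0)^{\frac12}+Cd$. Let
\[
F=\tfrac32q^2v^2+qv^3+\tfrac14v^4-\tfrac12v^2,\qquad V=Dv-F_v,\qquad c=x_t-1,
\]
where $F_v$ and $F_q$ denote partial derivatives. Then $\|F_v\|\lesssim\la^{-\frac12}$ and
\[
v_t=cv_z+V_z+P,\qquad P=\la^{-1}(bq_z+\la_t\La q).
\]
The localized energy $\cP=\int\phi(\frac12vDv-F)$ has gradient $\phi V+\frac12[D,\phi]v$ with respect to $v$. Hence
\begin{align*}
\frac{d\cP}{dt}={}&\int\varpi\big(\tfrac12vDv-F\big)+\frac12\int|\phi_z|(V^2+VDv)-\frac12(T_\phi v,V)\\
&+\int\phi(cq_z-q_t)F_q+\Big[\tfrac12(Dv,\phi P)+\tfrac12(\phi v,DP)-(\phi F_v,P)\Big]=:\sum_{j=1}^5J_j,
\end{align*}
where
\[
\varpi=\phi_t-c\phi_z=|\phi_z|\Big(c+\frac{x_tz}{4\ell}\Big).
\]
On the support of $\phi_z$ the last factor is comparable to $\la^{-1}$. So $\chi=\sqrt\varpi$ satisfies $|\chi|+\ell|\chi_z|\lesssim(\la\ell)^{-\frac12}$. On the support of $\phi$, we have $|q|+|zq_z|\lesssim\la^{\frac32}\ell^{-2}$.

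Let $n=\|\chi v\|^2+\|\Dh(\chi v)\|^2$. By H\"older's inequality and \eqref{vb},
\[
\int\varpi(v^4+v^6)\le\|\chi v\|_4^2\big(\|v\|_4^2+\|v\|_8^4\big)\lesssim\la^{\frac12}n .
\]
With \eqref{C1}, this gives $J_1\ge\frac14n-C\ell^{-2}$. Since $V^2+VDv=2V^2+VF_v\ge-\frac18F_v^2$ and $|\phi_z|\lesssim\la\varpi$, we get $J_2\ge-C(\la n+\ell^{-2})$. By \eqref{C3} and interpolation, $T_\phi$ is bounded on $H^{\frac12}$ when $\ell=1$. By scaling,
\[
|J_3|\lesssim\ell^{-2}\|\Dh v\|^2+\ell^{-3}\|v\|^2+\ell^{-2}\|v\|\|F_v\|\lesssim\ell^{-2}.
\]
On the support of $\phi$, $|cq_z-q_t|\lesssim\la^{-\frac12}\ell^{-2}$, and $\int\phi|F_q|\lesssim\la^{\frac12}$. So $|J_4|\lesssim\ell^{-2}$. For $|z|\ge\la$ we have $|P|+|zP_z|\lesssim z^{-2}$. We also have $|DP|\lesssim\la^{-1}z^{-2}$ there, by $\cL_\la q_z=0$ and $\cL_\la\La q=-q$. Thus $|J_5|\lesssim\ell^{-2}+\la^{-\frac12}\ell^{-\frac32}$. Altogether,
\[
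\frac{d\cP}{dt}\ge-C\la^{-\frac12}\ell^{-\frac32}.
\]
Let $\la_*=\sup_{(T,t_1]}\la$. Since $x_t$ is comparable to $1/\la$,
\[
\cP(t_0)-\cP(t_1)\lesssim\int_0^\infty\frac{\min\big(\la_*^{\frac12},\la(t_0)^{\frac12}+\tau\big)}{(R\la(t_0)+\tau)^{\frac32}}\,d\tau\lesssim R^{-\frac12}+\la_*^{\frac14}.
\]
At $t_0$ we have $\phi=\chi_-^2$, so \eqref{C1} gives $\cP(t_0)\ge\frac12\cE_-(t_0)-C(R^{-1}+\la(t_0))$. As $t_0\downarrow T$, we have $\ell(t_1)\to\infty$. Then $\phi v(t_1)\to0$ in $H^{\frac12}$, and $\cP(t_1)\to0$. It remains to let $t_1\downarrow T$.
\end{proof}

\subsection{Energy on the right}
\begin{lemma}\label{le:right}
We have $\displaystyle\limsup_{t_0\downarrow T}\frac1{t_1-t_0}\int_{t_0}^{t_1}\cE_+\,dt\lesssim R^{-\frac12}$.
\end{lemma}
\begin{proof}
For $L\ge1$, let $\chi=\chi_+\Phi_0(z/L)^{\frac12}$ and $\psi=\int_0^z\chi^2$. Then
\[
0\le\psi\le z\mathbf 1_{z>\la R},\qquad\psi\le2L,\qquad|\chi_z|\lesssim(\la R)^{-1},\qquad|\psi'|\lesssim|\la_t|\la R\lesssim\la^{\frac12}R .
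\]
We apply \eqref{kato} to $v$ and use \eqref{vb}. The term with $(1+b)\psi_z$ is nonpositive. The terms with $Dv$ equal $-\la\|\Dh(\chi v)\|^2+O(\la R^{-1})$. The quadratic terms containing $q$ are $O(\la R^{-4})$. The cubic and quartic terms and the term with $\psi'$ are $O(\la^{\frac32}R)$. The last term is bounded by
\[
\|v\|\big(|b|\|\psi q_z\|+|\la_t|\|\psi\La q\|\big)\lesssim\la R^{-\frac12}.
\]
Dividing by $\la$ and integrating, we obtain
\begin{equation}\label{right}
\int_{t_0}^{t_1}\|\Dh(\chi v)\|^2dt\le\frac12\int\psi v^2(t_0)+CR^{-\frac12}(t_1-t_0).
\end{equation}
If $T$ is finite, let $t_0\downarrow T$, so that the first term on the right is $O(L\la(t_0))\to0$. Then let $L\to\infty$ and use Fatou's lemma.

If $T=-\infty$, we let $L\to\infty$ first. It then suffices to show that $\int_{z>0}zv^2$ is bounded for $t\le t_1$. Let $\tilde u=q+v$ and $\mathfrak m(L)=\sup_{t\le t_1}\|\tilde u(t)\|_{L^2(z>L)}$. Fix $L\ge4$ and $t_2\le t_1$. For $t\le t_2$, put
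\[
\ell=L+\tfrac14\big(x(t_2)-x(t)\big),\qquad\phi=\Phi_+(z/\ell),\qquad\tilde\chi=\sqrt{\phi_z}.
\]
Since $\phi_t\le\frac12x_t\phi_z$,
\[
\frac12\frac d{dt}\int\phi\tilde u^2\le-\frac{x_t}4\|\tilde\chi\tilde u\|^2+\int\phi\tilde u\,D\tilde u_z+\frac34\int\phi_z\tilde u^4 .
\]
Split $\tilde u=u_1+u_2$ with $u_1=\Phi_+(4z/\ell)\tilde u$. By \eqref{C1} and \eqref{C2},
\[
\int\phi\tilde u\,D\pa_zu_1=\int\phi u_1D\pa_zu_1=-\|\Dh(\tilde\chi\tilde u)\|^2+O\big(\ell^{-2}\mathfrak m(L/4)^2\big).
\]
Away from the diagonal, the kernel of $D\pa_z$ is $O(|z-z'|^{-3})$. The supports of $\phi$ and $u_2$ are at distance at least $\ell/2$, so $|\int\phi\tilde u\,D\pa_zu_2|\lesssim\ell^{-2}\mathfrak m(L)$. The quartic term is $O(\la^{\frac12}\|\tilde\chi\tilde u\|_{H^{1/2}}^2)$ and is absorbed by the two negative terms. Hence $\frac d{dt}\int\phi\tilde u^2\le C\ell^{-2}\mathfrak m(L/4)$. Now $\int\phi\tilde u^2\lesssim\la\to0$ as $t\to-\infty$, and $\int^{t_2}\ell^{-2}dt\lesssim L^{-1}$. Therefore
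\[
\mathfrak m(2L)^2\lesssim L^{-1}\mathfrak m(L/4).
\]
Starting from $\mathfrak m\lesssim1$ and using this twice, we get $\mathfrak m(L)\lesssim L^{-\frac34}$. Dyadic summation bounds $\int_{z>0}z\tilde u^2$, and hence $\int_{z>0}zv^2$.
\end{proof}

\subsection{Proof of Proposition~\ref{pr:seq}}
Suppose that $\|w\|_\la^2\ge c_1\la$ near $T$, for some $c_1>0$. Take $R$ large, depending on $c_1$. By \eqref{Fsize} and \eqref{Dsize}, $c_1\la^{\frac12}\lesssim Y\lesssim\la^{\frac12}$ near $T$. By \eqref{Ymon}, $(\ln Y)'\le1$. Since $Y\to0$ as $t\downarrow T$, this forces $\int_T^{t_1}dt/\la=\infty$. Thus $x(t)\to-\infty$, and Lemma~\ref{le:left} applies.

Since $\chi_-^2+\chi_0^2+\chi_+^2=1$, \eqref{C1} gives, for any $h\in H^{\frac12}$,
\begin{equation}\label{IMS}
\|\Dh h\|^2=\sum_i\|\Dh(\chi_ih)\|^2+O\big((\la R)^{-1}\|h\|^2\big).
\end{equation}
Taking $h=w$, we find
\[
\cD=\tfrac12(\cL_\la w,w)+\tfrac12(\cL_\la\chi_0w,\chi_0w)-\frac\la2\sum_\pm\|\Dh(\chi_\pm w)\|^2+O(\ep\|w\|^2).
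\]
The second term is at least $-C\ep\|w\|^2$, by \eqref{coer} and \eqref{mass}. Taking $h=g$ in \eqref{IMS}, we find $\|\Dh(\chi_\pm g)\|^2\lesssim\la^{\frac12}+R^{-1}$. Thus, by \eqref{Fsize} and \eqref{Dsize},
\[
\cD\ge(1-C\ep)\cF-C\la\big(\cE_++\cE_-+R^{-1}+\la^{\frac12}\big).
\]
We insert this in \eqref{Yeq} and multiply by $2Y/\la$. For constants $c,C>0$ independent of $R$,
\[
\frac d{dt}Y^2\le-\frac{Y^2}{2\la}+C\big(\cE_++\cE_-+R^{-1}+\la^{\frac12}\big)\le-c\,c_1^2+C\big(\cE_++\cE_-+R^{-1}+\la^{\frac12}\big).
\]
Choose $R$ large and then $t_1$ close to $T$. By Lemmas~\ref{le:left} and~\ref{le:right},
\[
Y^2(t_1)\le Y^2(t_0)-\tfrac12c\,c_1^2(t_1-t_0)
\]
for $t_0$ close to $T$. As $t_0\downarrow T$, the right-hand side becomes negative, which is absurd.\qed

\section{End of the proofs}\label{S6}
\begin{proof}[Proof of Theorem~\ref{th2}]
We keep the setting of Section~\ref{S5}. For small $\nu>0$, let
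\[
u^\nu(t,x)=\mu^{\frac12}u(\mu^2t,\mu x),\qquad\mu=1+\nu .
\]
Then $M(u^\nu)=M(Q)$ and $E(u^\nu)=p_0+\nu p_0$. Fix $R$ large, and then $t_1$ close to $T$. The distance in \eqref{var} is scale invariant. So for all small $\nu$, the solution $u^\nu$ has a decomposition $(\la^\nu,x^\nu,w^\nu)$ on $(T/\mu^2,t_1/\mu^2]$, to which Proposition~\ref{pr:mon} applies with $\eta=0$. Let $\cF^\nu$ be its functional.

By Proposition~\ref{pr:seq}, there are times $t_n\downarrow T$ with $\|w(t_n)\|_{\la_n}^2=o(\la_n)$, where $\la_n=\la(t_n)$. The scaling maps $q(\la_n)$ exactly to $q(\la_n/\mu)$. By \eqref{A1} and \eqref{A2},
\[
\big\|\mu^{\frac12}g(\la_n,\mu\,\cdot)-g(\la_n/\mu)\big\|_{\la_n}\lesssim\nu\la_n^{\frac12}+\la_n^{\frac34}.
\]
Hence, by \eqref{dec}, $\|w^\nu\|_{\la^\nu}^2\lesssim(\nu^2+o(1))\la^\nu$ at time $t_n/\mu^2$. At that time, \eqref{Fsize} gives
\[
\cF^\nu\le\big(C\nu^2+o(1)-\nu p_0\big)\la^\nu<0,
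\]
provided that $\nu$ is small and $n$ is large, depending on $\nu$. By \eqref{Ymon} with $\eta=0$, the functional $\cF^\nu$ remains negative up to time $t_1/\mu^2$. There, \eqref{Fsize} and \eqref{Dsize} yield $\|w^\nu\|^2\lesssim\nu\la^\nu$.

As $\nu\downarrow0$, $u^\nu(t_1/\mu^2)\to u(t_1)$ in $H^{\frac12}$. By continuity of the decomposition, $w(t_1)=0$. So $u(t_1)=f(\la(t_1),\cdot-x(t_1))$ is a translate of $S(t_2)$ for some $t_2>0$. By uniqueness for the Cauchy problem, $u$ is a space-time translate of $S$. In particular $T$ is finite. Undoing the initial scaling and change of sign gives the stated formula.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th1}]
Let $s\ge5$ be an integer, and take $N$ large in Proposition~\ref{pr:ex}. By Theorem~\ref{th2}, $S_N(t,x)=\pm S(t,x-x_0)$. By \eqref{param}, both $S_N-B$ and $S-B$ tend to $0$ in $L^2$ as $t\downarrow0$. So the sign is $+$ and $x_0=0$. Thus $S(t)\in H^\infty$, first for small $t$ and then on $(0,T^+)$ by persistence of regularity. Smoothness in time follows from the equation.

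It remains to prove \eqref{asym} with $U$ in place of $S$. By \eqref{param}, for all $s\ge0$,
\[
\big\|D^s\big(q(\bar\la,\cdot-\bar x)-B\big)\big\|\lesssim t^{1-s-}.
\]
The correction $g$ of Proposition~\ref{pr:prof} lies in $\cX^{\frac12}$, so \eqref{norms} gives the first estimate. By \eqref{sigma} and \eqref{norms}, $\|g+A\la^{\frac12}\theta\|\lesssim\la^{1-}$. By \eqref{param}, $\|\bar\la^{\frac12}\theta(x-\bar x)-e^{\frac x2}\mathbf 1_{x<\ln t}\|\lesssim t^{1-}$. This gives the second estimate.
\end{proof}

\end{document}
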